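\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}

\title[Sharp incidence bounds and Fourier decay]{Sharp incidence bounds for transversal families and Fourier decay on convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

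\begin{document}

\begin{abstract}
We strengthen the two-ends Furstenberg inequality of O'Regan, Wu and Yi in two ways. We find the optimal cost of the two-ends hypothesis, and we determine the least possible size of a configuration whose shadings and pencils have arbitrary prescribed branching functions. As an application, we prove the sharp $L^p$ Fourier decay of $s$-Frostman measures on convex curves for all $p\geq2$ and $s\in(0,1]$. The case $p=6$ was conjectured by Orponen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Orponen, Py\"or\"al\"a and Yi \cite{OPY} showed that the Furstenberg set theorem extends from lines to the following class of curves.

\begin{definition}
A family $\cF\subset C^2([-2,2])$ is \emph{$\fT$-transversal} if
\[|f(x)-g(x)|+|f'(x)-g'(x)|\geq\fT^{-1}\|f-g\|_{C^2},\qquad f,g\in\cF,\ x\in[-2,2].\]
A \emph{$\de$-configuration} consists of a non-empty $\de$-separated $\fT$-transversal family $\cF$ in the unit ball of $C^2$ and, for each $f\in\cF$, a non-empty set $\cP(f)$ of dyadic $\de$-squares in $[-1,1]^2$ meeting the graph of $f$. We call $\cP(f)$ the \emph{shading} of $f$ and $\cF(p)=\{f:p\in\cP(f)\}$ the \emph{pencil} of $p$. We write
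\[\bE=\bigcup_{f\in\cF}\cP(f),\qquad \cI=\sum_{f\in\cF}|\cP(f)|.\]
\end{definition}

Let $t\in(0,2)$ and $t^*=\min\{t,2-t\}$. Suppose that $\cF$ is a $(\de,t)$-KT set, and that the shadings are $(\eps_1,\eps_2)$-two-ends $(\de,t^*,\gamma)$-KT sets with at least $\lambda\de^{-1}$ squares; see Section \ref{sec2} for these terms. The main theorem of O'Regan, Wu and Yi \cite{OWY} states that
\begin{equation}\label{eq-old}
|\bE|\geq\de^{\eps+t\eps_1/2}\,\de^{(t-1)/2}\gamma^{-1/2}\lambda^{1/2}\,\cI.
\end{equation}
For lines this is due to Wang and Wu \cite{WW1,WW2}. Our first result has the same shape.

\begin{thm}\label{thm-A}
Let $t\in(0,2)$, $\fT\geq1$, $0<\eps_2<\eps_1\leq1$ and $\eps>0$. If $\de$ is small enough in terms of these parameters, the following holds for all $A,C\geq1$. Consider a $\de$-configuration such that
\begin{itemize}
\item $\cF$ is a $(\de,t,C)$-KT set;
\item each $\cP(f)$ is a $(\de,t^*,A)$-set, and is $(\eps_1,\eps_2)$-two-ends if $\eps_1<1$.
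\end{itemize}
Then
\begin{equation}\label{eq-A}
|\bE|\geq\de^{\eps+t^*\eps_1/2}\,\de^{(t-1)_+}C^{-1}A^{-1/2}\,\cI.
\end{equation}
For each $t$ and $\eps_1$, the exponent $t^*\eps_1/2$ cannot be replaced by a smaller one independent of $\eps_2$.
\end{thm}

In the setting of \eqref{eq-old} one may take $A\sim\gamma\de^{1-t^*}/\lambda$. This gives \eqref{eq-old} with $t^*\eps_1/2$ in place of $t\eps_1/2$, which is a gain for every $t>1$.

Both inequalities reduce a shading to a few numbers. Our main result keeps all of its scales and has no Katz--Tao or two-ends hypothesis. Let $x_p$ be the abscissa of the left side of $p$, and put
\[X(f)=\{x_p:p\in\cP(f)\},\qquad\Theta(p)=\{f'(x_p):f\in\cF(p)\}.\]

\begin{definition}
A \emph{branching function} is a non-decreasing $1$-Lipschitz function $\beta$ on $[0,1]$ with $\beta(0)=0$. A set $Z\subset\R$ is \emph{$(\de,\beta,\eta)$-uniform} if $|Z|_\de\geq\de^{\eta-\beta(1)}$ and
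\[|Z|_{\de^a}\leq\de^{-\eta-\beta(a)},\qquad|Z\cap I|_\de\leq\de^{-\eta+\beta(a)-\beta(1)}\]
for all $a\in[0,1]$ and all intervals $I$ of length $\de^a$. For branching functions $\beta,\alpha$, set
\[(\beta\star\alpha)(c)=\sup\,\min\{1,\beta'(a)+\alpha'(b)\},\qquad c\in(0,1).\]
The supremum runs over all $a,b>0$ with $a+b=c$ at which both derivatives exist and are positive. It is $0$ if there are none.
\end{definition}

The function $\beta\star\alpha$ is Lebesgue measurable, since its superlevel sets are projections of Borel sets.

\begin{thm}\label{thm-B}
Let $\beta,\alpha$ be any branching functions, and let $J=\int_0^1\beta\star\alpha$. For all $\fT\geq1$ and $\eps>0$ there are $\eta,\de_0>0$ such that the following holds for $\de\leq\de_0$. If, in a $\de$-configuration, every $X(f)$ is $(\de,\beta,\eta)$-uniform and every $\Theta(p)$, $p\in\bE$, is $(\de,\alpha,\eta)$-uniform, then
\begin{equation}\label{eq-B}
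|\bE|\geq\de^{\eps-\beta(1)-J},\qquad|\cF|\geq\de^{\eps-\alpha(1)-J}.
\end{equation}
For every pair $\beta,\alpha$, both exponents are optimal, already for lines.
\end{thm}

The uniformity assumptions only fix notation: by Lemma \ref{lem-config}, any sequence of configurations with $\de\to0$ satisfies them for some $\beta,\alpha$ after pigeonholing. When $\beta'$ and $\alpha'$ are indicator functions of initial intervals, \eqref{eq-B} is the Szemer\'edi--Trotter bound. Earlier sharp estimates for tubes, such as \cite{RW,DW,WW2,OS2}, treat particular non-concentration conditions.

A localised form of Theorem \ref{thm-B} improves \eqref{eq-old} by a power of $\de$ even when $t=1$ and $\eps_1$ is negligible. In the next example, \eqref{eq-old} gives the factor $\lambda^{1/2}$.

\begin{cor}\label{cor-quarter}
Let $x_0,d\in(0,1)$, $\beta(a)=\min\{a,x_0\}+d(a-x_0)_+$ and $\lambda=\de^{1-\beta(1)}$. For all $\fT\geq1$ and $\eps>0$ there are $\eta,\de_0>0$ such that the following holds for $\de\leq\de_0$. If $\cF$ is a $(\de,1,\de^{-\eta})$-KT set and every $X(f)$ is $(\de,\beta,\eta)$-uniform, then
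\[|\bE|\geq\de^\eps\lambda^{1/4}\,\cI.\]
The exponent $1/4$ is optimal.
\end{cor}

We do not determine the optimal exponent for a Katz--Tao family and a general $\beta$ when the pencils are left unspecified.

\subsection{Sketch of the proofs and structure of the paper}
Two incidences can be compared at three precisions: $\de^a$ in position, $\de^b$ in slope and $\de^c$ in height. After pigeonholing, the corresponding covering numbers are recorded by a submodular function $F(a,b,c)$, which we call the profile. For lines, this device is due to Cohen, Pohoata and Zakharov \cite{CPZ}. In Section \ref{sec2} we turn the Furstenberg set theorem into inequalities for $F$ on triangles of scales.

Section \ref{sec3} contains the incidence theorems. Theorem \ref{thm-A} follows by tracking one minimum as $a$ increases, which replaces the induction on scales in \cite{WW2,OWY}. Theorem \ref{thm-B} rests on a chain rule (Lemma \ref{lem-chain}) that lets us choose the most favourable splitting $c=a+b$ separately for each $c$.

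In Section \ref{sec4} we build a profile from the wave packets that dominate a Fourier transform. Keeping only packets of the dominant size is akin to the pruning of Guth, Maldague and Wang \cite{GMW}. The uncertainty principle confines us to the region $a+2b\leq1$, and interference between packets acts as a boundary condition on its edge. We show that the minimum from Theorem \ref{thm-A}, with $t=1$, grows at the same rate in the presence of this boundary.

\subsection{A Fourier-analytic application}
Let $\mathbf c\geq1$, let $\phi\in C^2([-1,1])$ satisfy $\|\phi\|_{C^2}\leq\mathbf c$ and $|\phi''|\geq1/\mathbf c$, and let $\Gamma$ be its graph.

\begin{thm}\label{thm-C}
Let $s\in(0,1]$ and $2\leq p<\infty$. Let $\mu$ be a Borel measure on $\Gamma$ with $\mu(B(z,r))\leq r^s$ for all $z\in\R^2$ and $r>0$. Then, for all $\eps>0$ and $R\geq1$,
\[\|\hat\mu\|_{L^p(B_R)}^p\leq C(\mathbf c,s,p,\eps)\,R^{2-\min\{ps/2,\;3s,\;1+s\}+\eps}.\]
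The exponent is optimal for all $s$ and $p$.
\end{thm}

For $p=6$ the decay is $\min\{3s,1+s\}$, as conjectured by Orponen \cite{O}. This was known for $s\geq2/3$ \cite{OPP,Yi}. For smaller $s$, Demeter and Wang \cite{DW} obtained $9s/4$ when $s\leq1/2$. The best previous decay was $5s/2$, proved for the parabola by Demeter and O'Regan \cite{DO1} and for $C^3$ curves in \cite{OWY}. For sufficiently large $p$, see \cite{OPP,OPY}.

\begin{cor}\label{cor-energy}
If $P\subset\Gamma$ is a $\de$-separated $(\de,s,C)$-KT set, $0<s\leq1$, then
\[|\{z\in P^6:|z_1+z_2+z_3-z_4-z_5-z_6|\leq\de\}|\lesssim_{\mathbf c,s,C,\eps}\de^{-\eps}\max\{\de^{-3s},\de^{1-5s}\}.\]
If $K\subset\Gamma$ is compact, then $\dim_{\rm H}(K+K+K)\geq\min\{3\dim_{\rm H}K,1+\dim_{\rm H}K\}$.
\end{cor}

The energy bound is listed as open in \cite{De,DO2}. Its analogue for exact equalities was proved by Cushman, Demeter and Wu \cite{CDW}. Orponen and Shmerkin \cite[Theorem 6.9]{OS3} proved the sumset bound for Ahlfors regular subsets of the parabola of dimension at most $1/2$.

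\section{Preliminaries}\label{sec2}

\subsection{Notations and definitions}
We write $|P|$ for cardinality and $|P|_r$ for the $r$-covering number. A set $P$ in a metric space is a \emph{$(\de,s,C)$-set} if $|P\cap B(x,r)|_\de\leq Cr^s|P|_\de$ for all $x$ and $r\in[\de,1]$. It is a \emph{$(\de,s,C)$-KT set} if instead $|P\cap B(x,r)|_\de\leq C(r/\de)^s$. A shading is \emph{$(\eps_1,\eps_2)$-two-ends} if no ball of radius $\de^{\eps_1}$ meets more than a fraction $\de^{\eps_2}$ of its squares. A constant in this condition can be absorbed by lowering $\eps_2$.

Constants in $\lesssim$ and $O(\cdot)$ may depend on $\fT$. Given an auxiliary integer $n$, the symbols $\lessapprox$ and $\approx$ hide factors $C_n(\log(1/\de))^{C_n}$. For $s\in(0,1]$ and $t\in[0,2]$, put
\[\varphi_s(t)=\min\{t,\tfrac{s+t}2,1\},\qquad\psi_s(t)=t-\varphi_s(t)=\max\{0,\tfrac{t-s}2,t-1\}.\]
Our only deep input is \cite[Theorem 1.11]{OPY}. For lines it is the theorem of Ren and Wang \cite{RW}, which builds on Orponen and Shmerkin \cite{OS1}.

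\begin{thm}\label{thm-F}
Given $s\in(0,1]$, $t\in[0,2]$, $\fT\geq1$ and $\nu>0$, there are $\eta,\de_0>0$ such that the following holds for dyadic $\de\leq\de_0$. Let $\cF$ be a non-empty $\fT$-transversal $(\de,t,\de^{-\eta})$-set in the unit ball of $C^2([-2,2])$. For $f\in\cF$, let $\cP(f)$ be a $(\de,s,\de^{-\eta})$-set of at least $M\geq1$ dyadic $\de$-squares in $[-1,1]^2$ meeting the graph of $f$. Then $|\bigcup_f\cP(f)|\geq\de^{\nu-\varphi_s(t)}M$.
\end{thm}

\subsection{Flags and cells}
Let $\cF$ be a $\fT$-transversal family in the unit ball, not necessarily separated. A \emph{flag} is a pair $(x,f)\in[-1,1]\times\cF$. Order the set
\[\DD=\{(a,b,c)\in[0,1]^3:b\leq c\leq a+b\}\]
coordinatewise. It is closed under the coordinatewise maximum $\vee$. For $v=(a,b,c)\in\DD$, two flags $(x,f)$ and $(x',g)$ are \emph{$v$-close} if
\[|x-x'|\lesssim\de^a,\qquad|f'(x)-g'(x)|\lesssim\de^b,\qquad|f(x)-g(x)|\lesssim\de^c.\]
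Since $b\leq c$, transversality then gives $\|f-g\|_{C^2}\lesssim\de^b$. Since $c\leq a+b$, the last two inequalities persist when $x$ moves by $O(\de^a)$. Thus closeness is symmetric and transitive up to constants.

Cut $[-1,1]$ into intervals $I$ of length $\de^a/2$, the last possibly shorter, with centres $x_I$. A \emph{$v$-cell} is the set of flags for which $x$ lies in a given $I$, while $f'(x_I)$ and $f(x_I)$ lie in given intervals of the grids $\de^b\Z$ and $\de^c\Z$. Flags in one $v$-cell are $v$-close. Conversely, if $v\leq v'$, a set of $v$-close flags meets $O(\de^{-\|v'-v\|_1})$ of the $v'$-cells. Flags that are $v$-close and $v'$-close are $(v\vee v')$-close.

\subsection{Uniform sets and profiles}
Let $\DD_n=\DD\cap n^{-1}\Z^3$.

\begin{lemma}\label{lem-unif}
Let $\Omega$ be a non-empty list of at most $\de^{-5}$ flags, repetitions allowed. Consider its partitions into $v$-cells, $v\in\DD_n$, and at most two further partitions. There is $\Omega'\subset\Omega$ with $|\Omega'|\approx|\Omega|$ such that, in each partition, the parts $Q$ meeting $\Omega'$ have the same size up to a factor $2$ and satisfy $|Q\cap\Omega'|\approx|Q|$.

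Let $\de^{-F_\de(v)}$ be the number of $v$-cells meeting $\Omega'$. For $v\leq v'$ in $\DD_n$:
\begin{enumerate}
\item[(a)] if a $v$-cell $Q$ meets $\Omega'$, then $Q\cap\Omega'$ meets $\gtrapprox\de^{F_\de(v)-F_\de(v')}$ of the $v'$-cells;
\item[(b)] a set of $v$-close flags in $\Omega'$ meets $\lessapprox\de^{F_\de(v)-F_\de(v')}$ of the $v'$-cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k$ be the number of partitions. Pigeonholing the dyadic sizes of the $k$ parts containing a flag gives a subset of size $\kappa|\Omega|$, with $\kappa\approx1$. As long as some part $Q$ contains a positive number of remaining flags smaller than $\kappa|Q|/(2k)$, delete them. At most $\kappa|\Omega|/2$ flags are deleted in total. Let $\Omega'$ be the rest.

Every $v$-cell meeting $\Omega'$ contains $\approx\de^{F_\de(v)}|\Omega'|$ flags of $\Omega'$, which gives (a). For (b), the $v'$-cells in question lie in a union of $O(1)$ $v$-cells.
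\end{proof}

Now take a sequence of such lists with $\de\to0$ and $\fT$ fixed. Let $n\to\infty$ so slowly that any product of $n$ factors hidden in $\lessapprox$ is $\de^{o(1)}$. The lists may depend on $n$. Extend $F_\de$ to $\DD$ by rounding coordinates up. Up to errors $O_n(\log\log(1/\de)/\log(1/\de))$, the function $F=F_\de$ satisfies $F(0)=0$ and, on $\DD_n$,
\begin{align}
0\leq F(v')-F(v)&\leq\|v'-v\|_1&&\text{if }v\leq v',\label{eq-lip}\\
F(v\vee v')-F(v')&\leq F(v)-F(u)&&\text{if }u\leq v\text{ and }u\leq v'.\label{eq-sub}
\end{align}
To see \eqref{eq-sub}, note that the flags of $\Omega'$ in one $v'$-cell are $u$-close. By (b) they meet $\lessapprox\de^{F(u)-F(v)}$ of the $v$-cells, and hence at most about as many $(v\vee v')$-cells. Now apply (a).

By the Arzel\`a--Ascoli argument, a subsequence of $F_\de$ converges uniformly. We call any such limit $F$ a \emph{profile}. It satisfies \eqref{eq-lip} and \eqref{eq-sub} exactly on $\DD$. In particular, \emph{an increment of $F$ in one variable can only shrink when the other two variables grow}. We refer to this as monotonicity.

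\subsection{Furstenberg estimates for profiles}
Fix a profile $F$ and write $G(a,b)=F(a,b,a+b)$. A \emph{triangle} is a triple $T=(a,b,h)$ of non-negative numbers with $a+b+h\leq1$. With $c=a+b$ and $0\leq y\leq h$, define
\begin{align*}
L_T(y)&=G(a,b+y)-G(a,b),\\
\beta_T(y)&=F(a+y,b+h,c+h)-F(a,b+h,c+h),\\
\alpha_T(y)&=F(a+h,b+y,c+h)-F(a+h,b,c+h).
\end{align*}
These describe the curves, shadings and pencils seen in an $(a,b,c)$-cell at relative resolution $\de^h$. Put
\[\sigma(T)=\beta_T(h),\qquad m(T)=\alpha_T(h),\qquad J(T)=L_T(h)-m(T).\]
Then
\begin{equation}\label{eq-id}
G(a+h,b)=G(a,b+h)+\sigma(T)-m(T)=G(a,b)+\sigma(T)+J(T).
\end{equation}
We write $T_0=(0,0,1)$ for the full triangle.

\begin{lemma}\label{lem-F}
Let $s\in(0,1]$ and $t\in[0,2]$. If $\beta_T(y)\geq sy$ and $L_T(y)\geq ty$ on $[0,h]$, then $J(T)\geq h\varphi_s(t)$.
\end{lemma}

\begin{proof}
Assume $h>0$. Round $a,b,h$ down to multiples of $1/n$, which changes all exponents by $o(1)$. Fix an $(a,b,c)$-cell $Q$ meeting $\Omega'$, its interval $I$, and the curve $f_0$ of one of its flags. With a small constant $\kappa=\kappa(\fT)$, set
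\[\tilde f(X)=\kappa\de^{-c}(f-f_0)(x_I+\de^aX/2),\qquad X\in[-2,2].\]
At each point $x=x_I+\de^aX/2$, transversality and $c=a+b$ give
\begin{align*}
\|\tilde f-\tilde g\|_{C^2}&\sim|\tilde f(X)-\tilde g(X)|+|\tilde f'(X)-\tilde g'(X)|\\
&\sim\kappa\big(\de^{-c}|f(x)-g(x)|+\de^{-b}|f'(x)-g'(x)|\big).
\end{align*}
So the rescaled curves of $Q$ form an $O(1)$-transversal family in the unit ball. Balls of radius $\de^y$ in this family correspond to $(a,b+y,c+y)$-closeness.

For each $(a,b+h,c+h)$-cell $Q'$ meeting $Q\cap\Omega'$, choose the curve $f$ of one flag in $Q'\cap Q\cap\Omega'$. Let $r\sim\de^h$ be dyadic. Shade $\tilde f$ by the $r$-squares containing the points $(X,\tilde f(X))$, where $x_I+\de^aX/2$ runs over the abscissae of the flags in $Q'\cap\Omega'$. By Lemma \ref{lem-unif}(a),(b) and our hypotheses, the chosen curves form an $(r,t,r^{-o(1)})$-set, and each shading is an $(r,s,r^{-o(1)})$-set of $\de^{-\sigma(T)+o(1)}$ squares.

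The flags used here are all $(a,b,c)$-close, and those in one $(a+h,b,c+h)$-cell produce $O(1)$ squares. By (b) and \eqref{eq-id}, the union of the shadings has at most $\de^{-\sigma(T)-J(T)-o(1)}$ squares. Theorem \ref{thm-F} finishes the proof.
\end{proof}

To remove the hypothesis on $L_T$, we cut it into pieces of increasing slope, as in \cite{OS2}. Define
\[K_t(T)=\max_{0\leq y\leq h}\,[L_T(h)-L_T(y)-t(h-y)].\]

\begin{lemma}\label{lem-block}
Let $t\in[0,2]$. Every triangle satisfies $m(T)\leq K_t(T)+h\min\{t,1\}$. If $\beta_T(y)\geq sy$ on $[0,h]$ for some $s\in(0,1]$, then
\[m(T)\leq K_t(T)+h\psi_s(t)\qquad\text{and}\qquad m(T)\leq\tfrac12L_T(h).\]
\end{lemma}

\begin{proof}
The first claim holds because $m(T)\leq\min\{h,L_T(h)\}$, by \eqref{eq-lip} and \eqref{eq-sub}.

Take $0=t_0<\dots<t_k=2$ with gaps at most $\zeta$ and with $t$ among the $t_j$. Let $y_j$ be the smallest minimiser of $L_T(y)-t_jy$, and let $y_{k+1}=h$. Then $0=y_0\leq y_1\leq\dots\leq y_{k+1}$. Put $h_j=y_{j+1}-y_j$ and $T_j=(a,b+y_j,h_j)$. By minimality, and since $L_T$ is $2$-Lipschitz,
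\[L_{T_j}(y)\geq t_jy,\qquad\ell_j:=L_{T_j}(h_j)\leq(t_j+\zeta)h_j.\]
Monotonicity gives $\beta_{T_j}\geq\beta_T$ on $[0,h_j]$ and $m(T)\leq\sum_jm(T_j)$. By Lemma \ref{lem-F},
\[m(T_j)\leq\ell_j-h_j\varphi_s(t_j).\]
If $t_j<t$, the right side is at most $h_j(\psi_s(t)+\zeta)$. If $t_j\geq t$, it is at most $\ell_j-th_j+h_j\psi_s(t)$, and these terms $\ell_j-th_j$ add up to $K_t(T)$. Finally, $\varphi_s(t_j)\geq t_j/2$ gives $m(T_j)\leq(\ell_j+\zeta h_j)/2$ for every $j$. Sum over $j$ and let $\zeta\to0$.
\end{proof}

The next lemma is an incidence form of the $ABC$ sum-product theorem of \cite{OS1}.

\begin{lemma}\label{lem-abc}
If $\beta_T(y)\geq sy$ and $\alpha_T(y)\geq s'y$ on $[0,h]$, with $s,s'\in(0,1]$, then $J(T)\geq h\min\{1,s+s'\}$.
\end{lemma}

\begin{proof}
Let $t=\inf_{y>0}L_T(y)/y$. Given $\zeta>0$, choose $y>0$ with $L_T(y)\leq(t+\zeta)y$, and let $T'=(a,b,y)$. Monotonicity and Lemma \ref{lem-F} give
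\[s'y\leq m(T')\leq(t+\zeta)y-y\varphi_s(t).\]
Hence $\psi_s(t)\geq s'$, so $t\geq s+2s'$ or $t\geq1+s'$. In both cases $\varphi_s(t)\geq\min\{1,s+s'\}$. Apply Lemma \ref{lem-F} to $T$.
\end{proof}

\section{Two-ends Furstenberg inequality}\label{sec3}

We argue by contradiction throughout, so we first relate a sequence of configurations to its profile. Let $\Omega$ list the flags $(x_p,f)$ with $p\in\cP(f)$. In Lemma \ref{lem-unif}, include the partitions according to $f$ and according to $p$. Write $L=L_{T_0}$, $\beta_0=\beta_{T_0}$ and $\alpha_0=\alpha_{T_0}$.

\begin{lemma}\label{lem-config}
Along a subsequence, the following hold.
\begin{enumerate}
\item[(i)] $|\cF|\geq\de^{-L(1)+o(1)}$, $|\bE|\geq\de^{-G(1,0)+o(1)}$ and $\cI\leq\de^{-\alpha_0(1)-o(1)}|\bE|$.
\item[(ii)] For each $y\in[0,1]$, some ball of radius $\de^y$ contains at least $\de^{L(y)-L(1)+o(1)}$ curves of $\cF$.
\item[(iii)] Every shading or pencil represented in $\Omega'$ keeps a fraction $\de^{o(1)}$ of its elements. The remaining sets $X(f)$ are $(\de,\beta_0,o(1))$-uniform, and the remaining sets $\Theta(p)$ are $(\de,\alpha_0,o(1))$-uniform.
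\end{enumerate}
\end{lemma}

\begin{proof}
By separation and transversality, the $(0,1,1)$-cells, $(1,0,1)$-cells and $(1,1,1)$-cells correspond, up to bounded multiplicity, to curves, squares and incidences. This gives (i). Part (ii) follows from Lemma \ref{lem-unif}(a) with $v=(0,y,y)$ and $v'=(0,1,1)$.

The flags of one curve meet as many $(a,1,1)$-cells as their abscissae meet $\de^a$-intervals, up to constants. Likewise, for the flags of one square, $(1,b,1)$-cells correspond to $\de^b$-intervals of slopes. So the upper bounds in (iii) follow from Lemma \ref{lem-unif}(b). The lower bounds hold because all remaining curves carry about the same number of flags, as do all remaining squares.
\end{proof}

\subsection{Proof of Theorem \ref{thm-A}}
The optimality claim is proved in Subsection \ref{sub-ex}. Suppose that \eqref{eq-A} fails along a sequence $\de\to0$. Taking $A$ and $C$ minimal, we may assume $A=\de^{-\omega+o(1)}$ and $C=\de^{-\kappa+o(1)}$. Lemma \ref{lem-config} gives
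\[K_t(T_0)\leq\kappa,\qquad\beta_0(a)\geq t^*a-\omega,\qquad\beta_0(\eps_1)\geq\eps_2\ \text{ if }\eps_1<1.\]
For a contradiction, it suffices to prove
\begin{equation}\label{eq-goalA}
\alpha_0(1)\leq\kappa+(t-1)_++\tfrac12t^*\eps_1+\tfrac12\omega.
\end{equation}

Consider
\[W(a)=\min_{0\leq b\leq1-a}[G(a,b)-tb]-\beta_0(a).\]
Then $W(0)\geq L(1)-t-\kappa$ and $W(1)=L(1)-\alpha_0(1)$. For any triangle $T=(a,b,h)$, monotonicity gives $\beta_T(y)\geq\beta_0(a+y)-\beta_0(a)$. Also,
\begin{equation}\label{eq-K}
G(a,b+h)-K_t(T)=\min_{0\leq y\leq h}[G(a,b+y)+t(h-y)].
\end{equation}
Combining these facts with \eqref{eq-id} and Lemma \ref{lem-block}, we get
\begin{equation}\label{eq-W}
W(a+h)\geq W(a)+h(t-\psi).
\end{equation}
Here we may always take $\psi=\min\{t,1\}=(t-1)_++t^*$. If $\beta_0(a+y)-\beta_0(a)\geq sy$ on $[0,h]$ with $0<s\leq t^*$, we may take $\psi=\psi_s(t)=(t-1)_++(t^*-s)/2$.

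Fix $\zeta\in(0,\eps_2)$, and take $0=s_0<s_1<\dots<s_k=t^*$ with gaps at most $\zeta$. Let $a_j$ be the smallest minimiser of $\beta_0(a)-s_ja$, let $a_{k+1}=1$, and put $h_j=a_{j+1}-a_j\geq0$. Since $\beta_0(a_1)\leq\zeta$, we have $a_1\leq\eps_1$. For $j<k$ we have $\beta_0(a_{j+1})-\beta_0(a_j)\leq(s_j+\zeta)h_j$. Apply \eqref{eq-W} on each $[a_j,a_{j+1}]$, with $s=s_j$ when $j\geq1$. This yields
\begin{align*}
\alpha_0(1)&\leq\kappa+(t-1)_++t^*a_1+\tfrac12\sum_{j=1}^{k-1}(t^*-s_j)h_j\\
&\leq\kappa+(t-1)_++\tfrac12t^*a_1+\tfrac12\big(t^*a_k-\beta_0(a_k)\big)+\zeta.
\end{align*}
Letting $\zeta\to0$ proves \eqref{eq-goalA}.\qed

\subsection{A chain rule and the proof of Theorem \ref{thm-B}}
Let $T=(a,b,Nh)$ be a triangle, $N\geq1$ an integer, and $T_{ij}=(a+ih,b+jh,h)$ for integers $i,j\geq0$ with $i+j<N$.

\begin{lemma}\label{lem-chain}
We have $J(T)\geq\sum_{k=0}^{N-1}\max_{i+j=k}J(T_{ij})$.
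\end{lemma}

\begin{proof}
Write $G_{ij}=G(a+ih,b+jh)$, $\sigma_{ij}=\sigma(T_{ij})$ and $m_{ij}=m(T_{ij})$. For $i+j=k\leq N$, set
\[\Sigma_k=G_{ij}-\sum_{i'<i}\sigma_{i',k-1-i'}-\sum_{j'<j}m_{k-1-j',j'}.\]
By \eqref{eq-id}, this does not depend on the choice of $(i,j)$. Compute $\Sigma_k$ at $(i,j)$ and $\Sigma_{k+1}$ at $(i,j+1)$. By monotonicity, $\sigma_{ij}$ is non-increasing in $j$ and $m_{ij}$ is non-increasing in $i$. Therefore
\[\Sigma_{k+1}-\Sigma_k\geq G_{i,j+1}-G_{ij}-m_{ij}=J(T_{ij}).\]
Finally, $\Sigma_0=G_{00}$, and monotonicity gives $\Sigma_N=G_{0N}-\sum_jm_{N-1-j,j}\leq G_{0N}-m(T)$.
\end{proof}

\begin{prop}\label{prop-loc}
Let $c_0\in[0,1)$ and $\alpha_0^{c_0}=(\alpha_0-\alpha_0(c_0))_+$. Every profile satisfies
\[L(1)-L(c_0)\geq\alpha_0(1)-\alpha_0(c_0)+\int_{c_0}^1\beta_0\star\alpha_0^{c_0}.\]
\end{prop}

\begin{proof}
Let $T=(0,c_0,1-c_0)$. Since $m(T)\geq\alpha_0(1)-\alpha_0(c_0)$, it suffices to bound $J(T)$ from below by the integral. Put $h=(1-c_0)/N$. Let $\iota_N$ equal $h^{-1}\max_{i+j=k}J(T_{ij})\geq0$ on the interval $c_0+[kh,(k+1)h)$. By Lemma \ref{lem-chain}, $J(T)\geq\int_{c_0}^1\iota_N$. By Fatou's lemma, it is enough to show that
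\[\liminf_{N\to\infty}\iota_N(a+b)\geq\min\{1,s+s'\}\]
whenever $a>0$, $b>c_0$, $a+b<1$, $\beta_0'(a)=s>0$ and $\alpha_0'(b)=s'>0$.

Let $k$ be the index of the interval containing $a+b$. For large $N$ there is a triangle $T_{ij}=(a_1,b_1,h)$ with $i+j=k$ and $|a_1-a|,|b_1-b|\leq2h$. By differentiability, uniformly for $y\in[0,h]$,
\[\beta_0(a_1+y)-\beta_0(a_1)=sy+o(h),\qquad\alpha_0(b_1+y)-\alpha_0(b_1)=s'y+o(h).\]
Fix a small $\zeta>0$. Let $a_2$ minimise $\beta_0(x)-(s-\zeta)x$ on $[a_1,a_1+h]$, and let $b_2$ minimise $\alpha_0(x)-(s'-\zeta)x$ on $[b_1,b_1+h]$. Then $e:=(a_2-a_1)+(b_2-b_1)=o(h)$. By monotonicity, the triangle $(a_2,b_2,h-e)$ satisfies the hypotheses of Lemma \ref{lem-abc} with $s-\zeta$ and $s'-\zeta$. As $F$ is Lipschitz,
\[J(T_{ij})\geq h\min\{1,s+s'-2\zeta\}-o(h).\]
Let $N\to\infty$ and then $\zeta\to0$.
\end{proof}

\begin{proof}[Proof of \eqref{eq-B}]
Take a sequence of counterexamples with $\de,\eta\to0$. By Lemma \ref{lem-config}(iii), $\beta_0=\beta$ and $\alpha_0=\alpha$. Proposition \ref{prop-loc} with $c_0=0$ gives $L(1)\geq\alpha(1)+J$. Then \eqref{eq-id} gives $G(1,0)\geq\beta(1)+J$. This contradicts Lemma \ref{lem-config}(i).
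\end{proof}

\subsection{Sharp examples}\label{sub-ex}
The following multi-scale version of the grid example in \cite{Wolff} proves the optimality claim in Theorem \ref{thm-B}.

\begin{lemma}\label{lem-ex}
Let $\beta,\alpha$ be branching functions and $\eta>0$. For all small dyadic $\de$, there is a $\de$-configuration of lines with the uniformity properties in Theorem \ref{thm-B} such that $|\bE|\leq\de^{-\eta-\beta(1)-J}$, and such that for every $c\in[0,1]$, every ball of radius $\de^c$ contains at most $\de^{-\eta-\int_c^1(\alpha'+\beta\star\alpha)}$ lines.
\end{lemma}

\begin{proof}
Fix $\zeta$ much smaller than $\eta$. By Lusin's theorem, there are compact sets $S,S'\subset(0,1)$ on which $\beta'$ and $\alpha'$, respectively, exist and are positive and continuous, with $\int_{S^c}\beta'+\int_{S'^c}\alpha'<\zeta$. For $0\leq i<n$, let $s_i$ be the maximum of $\beta'$ on $S\cap[i/n,(i+1)/n]$. Define $m_i$ in the same way from $\alpha'$ and $S'$, and put
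\[g_k=\max\big\{\min\{1,s_i+m_j\}:i+j\in\{k-1,k\},\ s_i,m_j>0\big\}.\]
Empty maxima are $0$. As $n\to\infty$, we have $s_{\lfloor na\rfloor}\to(\beta'1_S)(a)$ and $m_{\lfloor nb\rfloor}\to(\alpha'1_{S'})(b)$. By compactness, $\limsup g_{\lfloor nc\rfloor}\leq(\beta\star\alpha)(c)$. Fix $n>1/\zeta$ so large that the first two step functions are $2\zeta$-close to $\beta',\alpha'$ in $L^1$, and $\int(g_{\lfloor nc\rfloor}-(\beta\star\alpha)(c))_+\,dc<\zeta$.

Let $\rho=2^{-\ell}$, where $\ell$ is the largest integer with $\rho^n\geq5\de$. For a sequence $e=(e_i)$, define
\[Z(e,K)=\Big\{\sum_{i<n}\rho^iz_i:z_i\in2^{-\lfloor\ell e_i\rfloor}\Z\cap[0,K)\Big\}.\]
Let $X=Z(s,1)$, $\Theta=Z(m,1)$ and $Y=Z(g,1)$. Then $X$ is $(\de,\beta,O(\zeta))$-uniform and $\Theta$ is $(\de,\alpha,O(\zeta))$-uniform. Take the lines $x\mapsto(\theta x+y)/5$ with $(\theta,y)\in\Theta\times Y$, and shade each of them above $X$. The bound on the number of lines in a ball follows by counting digits.

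Consider a product $x_i\theta_j$ of digits. It vanishes if $s_i=0$ or $m_j=0$. Otherwise, if $s_i+m_j\leq1$, it belongs to $2^{-\lfloor\ell g_{i+j}\rfloor}\Z\cap[0,1)$. If $s_i+m_j>1$, it has the form $z+\rho z'$ with $z,z'\in\rho\Z\cap[0,1)$, and $g_k=1$ for $k\in\{i+j,i+j+1\}$, $k<n$. Hence $X\Theta+Y$ lies within $O_n(\de)$ of $Z(g,2n+1)$. It follows that
\[|\bE|\lesssim_n|X||Y|,\qquad\cI=|X||\Theta||Y|.\]
Repeatedly delete lines with fewer than $|X|/4$ remaining squares, and squares with fewer than $\cI/(4|\bE|)\gtrsim_n|\Theta|$ remaining lines. At least half of the incidences survive. Every remaining shading and pencil then occupies a fraction $\gtrsim_n1$ of $X$ or of $\Theta/5$, so it has the required uniformity.
\end{proof}

For the optimality in Theorem \ref{thm-A}, let $0<a_0<\eps_1-\eps_2$ and $\beta'=1_{[a_0,1]}$. If $t\leq1$, take $\alpha'=t1_{[1-a_0,1]}$, so that $\beta\star\alpha=0$. If $t>1$, take $\alpha'=1$ on $[0,a_0]$ and $\alpha'=t-1$ on $[a_0,1]$, so that $\beta\star\alpha=1_{(a_0,1)}$. In both cases $\alpha'+\beta\star\alpha\leq t$ and $\alpha(1)=(t-1)_++t^*a_0$. Up to factors $\de^{O(\eta)}$, Lemma \ref{lem-ex} gives a two-ends configuration with
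\[C=1,\qquad A=\de^{-t^*a_0},\qquad|\bE|=\de^{t^*a_0/2}\de^{(t-1)_+}A^{-1/2}\,\cI.\]
As $\eps_2\to0$, we may let $a_0\to\eps_1$.

\subsection{Proof of Corollary \ref{cor-quarter}}
A sequence of counterexamples has a profile with $\beta_0=\beta$ and $L(1)-L(c_0)\leq1-c_0$ for all $c_0$. Write $\alpha=\alpha_0$. Proposition \ref{prop-loc} gives
\begin{equation}\label{eq-q}
\int_{c_0}^1\alpha'\leq\int_{c_0}^1(1-\beta\star\alpha^{c_0}).
\end{equation}
We must show that $\alpha(1)\leq(1-d)(1-x_0)/4$. Let $S=\{b\in(0,1):\alpha'(b)>0\}$, which we may assume non-empty. Note that each $b\in S$ is approached from both sides by points where $\alpha'$ is at least $\alpha'(b)-o(1)$. Define
\[\theta(c)=\min\Big\{1,\sup_{b<c}\frac{\alpha'(b)}{1-d}\Big\},\qquad U=\{c\in(0,1):S\cap(c-x_0,c)=\emptyset\}.\]
For $\tau\in(0,1)$, the set $\{\theta>\tau\}$ is empty or is an interval $(c_0,1)$. On this interval, $\beta\star\alpha^{c_0}$ equals $1$ off $U$ and is at least $d+(1-d)\theta$ on $U$. Insert this into \eqref{eq-q} and integrate in $\tau$:
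\[\int\theta\alpha'\leq(1-d)\int_U\theta(1-\theta).\]
We also have $(1-\theta)\alpha'\leq(1-d)\theta(1-\theta)1_S$. Adding, we find that $\alpha(1)$ is at most $(1-d)/4$ times the sum of the measures of $U$ and $S$.

Let $b^*=\sup S$. Then $b^*\leq1-x_0$, since otherwise \eqref{eq-q} fails at any $c_0\in S\cap(1-x_0,1)$. The sets $U$, $S$ and $(b^*,b^*+x_0)$ are therefore disjoint subsets of $(0,1)$, and the bound follows.

For optimality, let $\ell=(1-x_0)/2$ and $\alpha'=\frac{1-d}21_{[0,\ell]}$. Then $\beta\star\alpha$ equals $1$ on $(0,1-\ell)$ and $(1+d)/2$ on $(1-\ell,1)$. Hence $\int_c^1(\alpha'+\beta\star\alpha)\leq1-c$ for all $c$, while $\alpha(1)=(1-d)(1-x_0)/4$. Apply Lemma \ref{lem-ex}.\qed

\section{Fourier decay}\label{sec4}

Since $|\hat\mu|\lesssim1$, it suffices to prove Theorem \ref{thm-C} for $2\leq p\leq6$. Fix $\mathbf c,s,p$, and consider any sequence of admissible triples $(\phi,\mu,R)$ with $R\to\infty$. We put $\de=1/R$ and $\bar b(a)=(1-a)/2$.

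\subsection{From wave packets to a profile}

\begin{prop}\label{prop-wave}
Along a subsequence, there are a profile $F$, a bounded function $w$ on $[0,1/2]$ and a branching function $D$ such that
\begin{equation}\label{eq-norm}
\|\hat\mu\|_{L^p(B_R)}^p\leq O(1)+R^{G(1,0)+\frac p2(1-s-w(0))+o(1)}
\end{equation}
and the following hold.
\begin{enumerate}
\item[(W1)] $w(b')-w(b)\geq b-b'-2(\alpha_0(b)-\alpha_0(b'))$ for $0\leq b'\leq b\leq1/2$.
\item[(W2)] $\Lambda(a):=w(\bar b(a))-G(a,\bar b(a))+D(a)$ is non-decreasing.
\item[(W3)] $H(a,b):=G(a,b)-D(a)+\Lambda(a)\geq b+(1-s)a$ for $b\leq\bar b(a)$.
\item[(W4)] If $T=(a,b,h)$ and $b+h\leq\bar b(a)$, then $\beta_T(y)\geq D(a+y)-D(a)$.
\end{enumerate}
\end{prop}

Informally, $R^{-w(b)}$ is the normalised $L^2$ mass, per unit length, of a dominant wave packet of dimensions $R^b\times R^{2b}$. Properties (W1), (W2) and (W3) come from the triangle inequality, orthogonality and the Frostman condition, respectively.

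\begin{proof}
Let $n=2N\to\infty$ slowly. In this proof, constants may depend on $\mathbf c$ and $N$. Increasing $R$ by a factor $R^{o(1)}$, we assume $R=\rho^{2N}$ with $\rho$ a large power of $2$. Identify $\mu$ with its projection to $[-1,1]$. After splitting $\mu$ in two, we assume that it lives on one dyadic unit interval $\tau_0$.

\medskip\noindent\textbf{Step 1: local maximal functions.}
A \emph{cap of level $j\leq N$} is a dyadic interval $\tau\subset\tau_0$ of length $\rho^{-j}$. Let $\vartheta_\tau$ be the value of $-\phi'$ at its left endpoint, and put
\[u_\tau(x,y)=\int_\tau e^{2\pi i(y\xi+x\phi(\xi))}\,d\mu(\xi),\qquad\|(x,y)\|_\tau=\rho^{-2j}|x|+\rho^{-j}|y-\vartheta_\tau x|.\]
Thus $u_{\tau_0}$ is $\hat\mu$ composed with a linear isometry. With $E_j=3(N-j+1)$, define
\[\cM_\tau g(z)=\sup_{z'}|g(z')|(1+\|z-z'\|_\tau)^{-E_j},\qquad A_\tau=\cM_\tau u_\tau.\]
Then $A_\tau$ is constant, up to a bounded factor, on unit balls of $\|\cdot\|_\tau$. If $\theta\subset\tau$ has level $j+1$, then $\|\cdot\|_\theta\leq\|\cdot\|_\tau$, and so $\cM_\tau u_\theta\leq A_\theta$.

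Let $g$ be $u_\tau$, or a sum of some of the $u_\theta$ with $\theta\subset\tau$. Its spectrum lies in a bounded multiple of a box dual to the unit ball of $\|\cdot\|_\tau$. The reproducing formula and Cauchy--Schwarz bound $|g(z)|^2$ by a constant times the right side of
\[\cM_\tau g(z)^2\lesssim\rho^{-3j}\int|g(z')|^2(1+\|z-z'\|_\tau)^{-2E_j}\,dz'.\]
The displayed inequality then follows from the triangle inequality for $\|\cdot\|_\tau$.

Given $r\geq\rho^j$ and a point $z_*$, let $\|(x,y)\|_*=\rho^{-2j}|x|+r^{-1}|y-\vartheta_\tau x|$. Suppose that points $z_i$ satisfy $\|z_i-z_*\|_*\lesssim1$, and that each unit ball of $\|\cdot\|_\tau$ contains $O(1)$ of them. Summing over $i$ gives
\begin{equation}\label{eq-sample}
\sum_i\cM_\tau g(z_i)^2\lesssim\rho^{-3j}\int|g|^2\omega,\qquad\omega(z)\sim(1+\|z-z_*\|_*)^{3-2E_j}.
\end{equation}
Convolving with a non-negative band-limited Schwartz function adapted to $\|\cdot\|_*$, we may choose $\omega$ so that $\hat\omega$ vanishes unless the frequency dual to $y$ is $O(1/r)$.

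\medskip\noindent\textbf{Step 2: constructing the flags.}
For a cap $\tau$ of level $j<N$, tile the plane by parallelograms of horizontal extent $\rho^{2j}$, slope $\vartheta_\tau$ and vertical thickness $\rho^{j+1}$. For each child $\theta$ of $\tau$, the function $A_\theta$ is constant on each tile up to a bounded factor. Given a tile, discard the children for which $A_\theta<R^{-10}$ at its centre. Sort the others into $O(\log R)$ classes $\Theta$ by the dyadic size of this value, and write $u_\Theta=\sum_{\theta\in\Theta}u_\theta$.

If $A_\tau(z)\geq R^{-2}$, choose a class $\Theta=\Theta(z,\tau)$ of the tile containing $z$ such that
\begin{equation}\label{eq-dom}
A_\tau(z)\lessapprox\cM_\tau u_\Theta(z)\lesssim|\Theta|A_\theta(z)\qquad\text{for all }\theta\in\Theta.
\end{equation}

By dyadic pigeonholing, there are $\lambda_0\geq1/R$ and a set $X\subset\Z^2\cap[-R,R]^2$ on which $A_{\tau_0}\sim\lambda_0$, such that
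\[\|\hat\mu\|^p_{L^p(B_R)}-O(1)\lessapprox|X|\lambda_0^p.\]
We may assume $X\neq\emptyset$, since otherwise the norm is $O(1)$ and Theorem \ref{thm-C} needs no proof for this triple. Choose $z\in X$ uniformly at random. Then successively choose $\tau_{j+1}$ uniformly in $\Theta(z,\tau_j)$. By \eqref{eq-dom}, $A_{\tau_j}(z)\geq R^{-2}$ at every stage, so the process is well defined. There are numbers $n_j,\lambda_j$ such that, with probability $\gtrapprox1$,
\[|\Theta(z,\tau_j)|\sim n_j\quad(j<N),\qquad A_{\tau_j}(z)\sim\lambda_j\quad(j\leq N).\]
Let $\Omega$ be the set of outcomes $(z,\tau_N)$ with these properties. Then $|\Omega|\approx|X|n_0\cdots n_{N-1}$.

To each outcome attach the point $z$ and the line through $z$ of slope $\vartheta_{\tau_N}$. Shrink the plane by $R$, and vertically by a further constant depending only on $\mathbf c$. The outcomes become flags of a $5$-transversal family in the unit ball. Apply Lemma \ref{lem-unif}, and write
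\[v_j=(a_j,b_j,c_j)=\big(1-\tfrac{2j}n,\ \tfrac jn,\ 1-\tfrac jn\big),\qquad w_j=1-s-b_j-2\log_R\lambda_j.\]
Since $\phi'$ is bi-Lipschitz, two flags are $v_j$-close precisely when their caps $\tau_j$ are within $O(\rho^{-j})$ of each other and their points satisfy $\|z-z'\|_{\tau_j}\lesssim1$.

In Steps 3--5, $F$ means $F_\de$, and relations between exponents hold up to $O_N(\log\log R/\log R)$.

\medskip\noindent\textbf{Step 3: counting slopes.}
Let $\nu_j=\log_R(n_j\cdots n_{N-1})$, with $\nu_N=0$. We claim that
\begin{equation}\label{eq-markov}
F(a,\tfrac12,c)-F(a,b_j,c)=\nu_j\qquad\text{if }(a,b_j,c)\in\DD_n,\ a\geq a_j,\ c\geq c_j.
\end{equation}
In one $(a,b_j,c)$-cell there are $O(1)$ choices of $\tau_j$. For $i\geq j$ and given $\tau_i$, the points $z$ of the cell lie in $O(1)$ tiles of $\tau_i$. So there are $O(\log R)$ possible classes, and $\lessapprox n_i$ choices of $\tau_{i+1}$. Hence there are $\lessapprox R^{\nu_j}$ choices of $\tau_N$, and each accounts for $O(1)$ of the $(a,\frac12,c)$-cells. This proves the upper bound.

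By monotonicity, it suffices to prove the lower bound for $a=c=1$. We have $F(1,\frac12,1)=\log_R|X|+\nu_0$. Counting the pairs $(z,\tau_j)$ gives $F(1,b_j,1)\leq\log_R|X|+\nu_0-\nu_j$. This proves \eqref{eq-markov}.

In particular, $G(1,0)=\log_R|X|$ and $\alpha_0(b_{j+1})-\alpha_0(b_j)=\log_Rn_j$. Therefore \eqref{eq-dom} gives
\begin{equation}\label{eq-w1}
w_j-w_{j+1}\geq\tfrac1n-2\big(\alpha_0(b_{j+1})-\alpha_0(b_j)\big).
\end{equation}

\medskip\noindent\textbf{Step 4: orthogonality.}
Fix an $(a_j,b_j,c_{j+1})$-cell meeting $\Omega'$. From its flags in $\Omega'$, select one in each $v_j$-cell that they meet. The selected flags involve $O(1)$ caps $\tau=\tau_j$, $O(1)$ tiles and $O(\log R)$ classes $\Theta$. Suppose that $k$ of them share all three.

Apply \eqref{eq-sample} with $g=u_\Theta$, $r=\rho^{j+1}$ and $z_*$ the centre of the tile. Each $u_\theta$ is orthogonal in $L^2(\omega)$ to all but $O(1)$ of the others. For $\theta\in\Theta$, we also have $|u_\theta(z)|\lesssim\lambda_{j+1}(1+\|z-z_*\|_*)^{E_j-3}$. So \eqref{eq-dom} gives
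\[k\lambda_j^2\lessapprox\rho^{-3j}n_j\lambda_{j+1}^2\int(1+\|z\|_*)^{-3}\,dz\lesssim\rho\,n_j\lambda_{j+1}^2.\]
By Lemma \ref{lem-unif}(a), this means
\[F(v_j)-F(a_j,b_j,c_{j+1})\leq w_j-w_{j+1}+\log_Rn_j.\]
Monotonicity gives $F(a_j,b_{j+1},c_{j+1})-F(a_j,b_j,c_{j+1})\geq\log_Rn_j$. By \eqref{eq-markov},
\[F(a_j,b_{j+1},c_{j+1})-F(v_{j+1})=F(a_j,\tfrac12,c_{j+1})-F(a_{j+1},\tfrac12,c_{j+1})=:d_j.\]
Together, these three relations give
\begin{equation}\label{eq-w2}
F(v_j)-F(v_{j+1})\leq w_j-w_{j+1}+d_j.
\end{equation}
Define $D_\de(a_j)=\sum_{i=j}^{N-1}d_i$, and note that $0\leq d_i\leq a_i-a_{i+1}$. If $b'\leq b_j$ is a multiple of $1/n$, then $(b',a_j+b')\leq(\frac12,c_{i+1})$ for all $i<j$. Monotonicity therefore gives
\begin{equation}\label{eq-w4}
F(a_i,b',a_j+b')-F(a_j,b',a_j+b')\geq D_\de(a_i)-D_\de(a_j),\qquad i\leq j.
\end{equation}

\medskip\noindent\textbf{Step 5: the Frostman condition.}
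Let $b\leq b_j$ be a multiple of $1/n$, and put $r=R^{1-a_j-b}\geq\rho^j$. Fix an $(a_j,b,a_j+b)$-cell meeting $\Omega'$, and again select one of its flags in $\Omega'$ from each $v_j$-cell that they meet. Let $k_\tau$ of the selected flags have $\tau_j=\tau$. Apply \eqref{eq-sample} with $g=u_\tau$ and $z_*$ one of their points. Expanding the square gives
\[k_\tau\lambda_j^2\lesssim\rho^{-3j}\cdot\rho^{2j}r\cdot(\mu\times\mu)\{(\xi,\xi')\in\tau^2:|\xi-\xi'|\lesssim1/r\}\lesssim\rho^{-j}r^{1-s}\mu(\tau).\]
The relevant caps lie in an interval of length $O(R^{-b})$, so $\sum_\tau k_\tau\lesssim\lambda_j^{-2}\rho^{-j}r^{1-s}R^{-sb}$. By Lemma \ref{lem-unif}(a),
\begin{equation}\label{eq-w3}
w_j-F(v_j)+G(a_j,b)\geq b+(1-s)a_j.
\end{equation}

\medskip\noindent\textbf{Step 6: passing to the limit.}
The step functions $b\mapsto w_{\lfloor nb\rfloor}$ are uniformly bounded. By \eqref{eq-w1}, each of them differs by $o(1)$ from the sum of a monotone function and a uniformly Lipschitz one. By Helly's theorem, a subsequence converges at every point of $[0,1/2]$ to a function $w$. We may also assume that $F_\de$ and the linear interpolants of $D_\de$ converge uniformly, to $F$ and $D$. The errors, summed over at most $N$ steps, are $o(1)$. Thus \eqref{eq-w1}, \eqref{eq-w2}, \eqref{eq-w3} and \eqref{eq-w4} give (W1)--(W4). Finally, \eqref{eq-norm} follows from the values of $|X|$ and $\lambda_0$.
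\end{proof}

\subsection{An estimate in the presence of the boundary}

\begin{lemma}\label{lem-bdry}
Assume \textup{(W1)--(W4)}, and let $a_*=\max\{a:D(a)=0\}$. Then
\[w(0)\geq(1-s)a_*+\tfrac12\big(1-a_*+D(1)\big).\]
\end{lemma}

\begin{proof}
Define
\[W(a)=\min_{0\leq b\leq\bar b(a)}[H(a,b)-b],\qquad K(a)=w(\bar b(a))-\bar b(a)-W(a).\]
Since $H(a,\bar b(a))=w(\bar b(a))$, the function $K$ is non-negative. It depends only on $G$ and is Lipschitz. The function $W$ is the sum of $\Lambda$ and a Lipschitz function, so it is differentiable almost everywhere. We have $W(1)=w(0)$, and $W(a)\geq(1-s)a$ by (W3). This settles the case $a_*=1$, so assume $a_*<1$. Let
\[\mathcal A=\{a\in(0,1):D'(a)>0\},\qquad\text{so that}\quad\inf\mathcal A=a_*.\]
Call $T=(a,b,h)$ \emph{admissible} if $b+h\leq\bar b(a)$. For such $T$, \eqref{eq-id}, (W2) and (W4) give
\begin{equation}\label{eq-transport}
H(a+h,b)\geq H(a,b+h)-m(T).
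\end{equation}
By monotonicity, $m(a,b,h)$ is non-increasing in $a$ and is at least $\alpha_0(b+h)-\alpha_0(b)$.

\medskip\noindent\textbf{Step 1: $W'\geq(1+D')/2$ almost everywhere on $\mathcal A$.}
Take $a\in\mathcal A$ such that $W$ and $K$ are differentiable at $a$, and $\alpha_0$ is differentiable at $\bar b(a)$. Let $0<d<D'(a)$. For small $h$, (W4) and Lemma \ref{lem-block} show that every admissible $T=(a,b,h)$ satisfies
\begin{equation}\label{eq-mloc}
m(T)\leq K_1(T)+h(1-d)/2.
\end{equation}

Suppose first that $K(a)>0$. Then $\bar b(a)$ is not a minimiser of $G(a,b)-b$. By continuity, for small $h$, any minimiser $b$ in the definition of $W(a+h)$ satisfies $b+h\leq\bar b(a)$. Now \eqref{eq-transport}, \eqref{eq-mloc} and \eqref{eq-K} give $W(a+h)\geq W(a)+h(1+d)/2$.

Suppose next that $K(a)=0$. Then $T=(a,\bar b(a)-h,h)$ has $K_1(T)=0$, so \eqref{eq-mloc} gives $\alpha_0'(\bar b(a))\leq(1-d)/2$. Also $K'(a)=0$, because $K\geq0$. By (W1),
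\[W'(a)=\frac d{da}\big[w(\bar b(a))-\bar b(a)\big]\geq1-\alpha_0'(\bar b(a))\geq\frac{1+d}2.\]
In both cases, let $d\uparrow D'(a)$.

\medskip\noindent\textbf{Step 2: $W(a_1)\geq W(a_0)+(a_1-a_0)/2$ whenever $a_0\in\mathcal A$ and $a_1\geq a_0$.}
There is $d>0$ such that $D(a_0+y)-D(a_0)\geq dy$ for all $0\leq y\leq1-a_0$. Write $H_0=H(a_0,\cdot)$ and $b_0=\bar b(a_0)$. By (W4) and the last inequality of Lemma \ref{lem-block},
\begin{equation}\label{eq-half}
m(a_0,b,z-b)\leq\tfrac12\big(H_0(z)-H_0(b)\big),\qquad0\leq b\leq z\leq b_0.
\end{equation}
Fix $b\leq\bar b(a_1)$. If $z:=b+a_1-a_0\leq b_0$, then \eqref{eq-transport} and \eqref{eq-half} give
\[H(a_1,b)\geq\tfrac12\big(H_0(z)+H_0(b)\big)\geq W(a_0)+b+\tfrac12(a_1-a_0).\]

Otherwise, put $z=1-a_1-b$ and $a'=1-2z$. Then $b\leq z<b_0$, $a'>a_0$, $\bar b(a')=z$ and $a'+(z-b)=a_1$. By (W1) and \eqref{eq-half},
\[H(a',z)=w(z)\geq H_0(b_0)+b_0-z-2m(a_0,z,b_0-z)\geq H_0(z)+b_0-z.\]
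Apply \eqref{eq-transport} to the triangle $(a',b,z-b)$, and use $m(a',b,z-b)\leq m(a_0,b,z-b)$ together with \eqref{eq-half}. We obtain
\begin{align*}
H(a_1,b)&\geq\tfrac12\big(H_0(z)+H_0(b)\big)+b_0-z\\
&\geq W(a_0)+b+b_0-\tfrac12(b+z)=W(a_0)+b+\tfrac12(a_1-a_0).
\end{align*}

\medskip\noindent\textbf{Step 3: conclusion.}
Let $V(a)=W(a)-a/2$, and fix $a_0\in\mathcal A$. For $a\in[a_0,1]$, put $\tilde V(a)=\sup\{V(a'):a'\in\mathcal A\cap[a_0,a]\}$. This function is non-decreasing. By Step 2, it equals $V$ on $\mathcal A\cap[a_0,1]$, and $\tilde V(1)\leq V(1)$. By Step 1, $\tilde V'\geq D'/2$ almost everywhere on $[a_0,1]$. Hence
\[w(0)-\tfrac12=V(1)\geq V(a_0)+\tfrac12\big(D(1)-D(a_0)\big).\]
Use $V(a_0)\geq(1-s)a_0-a_0/2$, and let $a_0\to a_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-C}}
If the estimate fails for some $p\in[2,6]$ and $\eps>0$, it fails along a sequence with $R\to\infty$. Apply Proposition \ref{prop-wave} to this sequence. By (W2) and (W3), $\Lambda(1)\geq\Lambda(0)=H(0,0)\geq0$. In other words, $G(1,0)\leq w(0)+D(1)$. By Lemma \ref{lem-bdry}, the exponent in \eqref{eq-norm} is at most
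\[D(1)+\frac p2(1-s)-\Big(\frac p2-1\Big)\Big((1-s)a_*+\frac{1-a_*+D(1)}2\Big)+o(1).\]
As $p\leq6$, this expression is non-decreasing in $D(1)$. Since $D(1)\leq1-a_*$, it is at most
\[2-(1+s)a_*-\frac{ps}2(1-a_*)+o(1)\leq2-\min\Big\{1+s,\frac{ps}2\Big\}+o(1).\]
This contradiction proves the estimate.

Optimality follows from the progression example of \cite{O}, which we recall. Let $\Gamma$ be the parabola, let $q=\lceil R^s\rceil$, and let $\kappa>0$ be a small constant. Spread unit mass evenly above the intervals $[j/q,j/q+\kappa/R]$, $0\leq j<q$. A constant multiple of this measure $\mu$ satisfies the Frostman condition. We have $|\hat\mu|\gtrsim1$ on the $\kappa$-neighbourhood of $(q\Z\times q^2\Z)\cap B_R$, whose area is $\gtrsim R^{2-\min\{3s,1+s\}}$. Moreover, $\int_{B_R}|\hat\mu|^2\gtrsim R^2/q$, so H\"older's inequality gives $\int_{B_R}|\hat\mu|^p\gtrsim R^{2-ps/2}$.\qed

\begin{proof}[Proof of Corollary \ref{cor-energy}]
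Spread mass $\de^s$ evenly over an arc of length $\de$ at each point of $P$. The resulting measure $\mu$ satisfies $\mu(B(z,r))\lesssim r^s$. Testing against a bump function with non-negative Fourier transform shows that the number of $6$-tuples is $\lesssim\de^{2-6s}\|\hat\mu\|_{L^6(B_{1/\de})}^6$. Now apply Theorem \ref{thm-C}.

For the second claim, let $0<s<\dim_{\rm H}K$, and take a non-zero $s$-Frostman measure $\mu$ on $K$. By Theorem \ref{thm-C}, $\int|\hat\mu(z)|^6|z|^{t-2}\,dz<\infty$ for $0<t<\min\{3s,1+s\}$. Thus $\mu*\mu*\mu$ has finite $t$-energy.
\end{proof}

\end{document}
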